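\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{parskip}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise,noabbrev]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\dcol}{d_{\mathrm{col}}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}

\title{The Bondy--Erd\H{o}s conjecture holds asymptotically\\ for odd cycles of polynomial length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $k$-colour Ramsey number of the cycle of length $2\ell+1$ is $(1+o(1))\,\ell\cdot 2^k$ as $\ell\to\infty$, uniformly over all $k\le \ell^{1/30}$. Thus the formula conjectured by Bondy and Erd\H{o}s is asymptotically correct once the length is polynomial in the number of colours. We also prove the upper bound $8k\ell\cdot 2^k\cdot(2k)^{k/\ell}$ for all $k$ and $\ell$, which gives the correct growth rate $(2+o(1))^k\,\ell$ as soon as $\ell/\log k\to\infty$.
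\end{abstract}

\section{Introduction}

For a graph $H$, let $R_k(H)$ be the least $n$ for which a monochromatic copy of $H$ appears however the edges of $K_n$ are coloured with $k$ colours. The classical estimates for odd cycles, due to Bondy and Erd\H{o}s~\cite{BE73} and to Erd\H{o}s and Graham~\cite{EG75}, are
\[
    \ell\cdot 2^k+1\le R_k(C_{2\ell+1})\le 2\ell\cdot (k+2)!.
\]
The Bondy--Erd\H{o}s conjecture asserts that the lower bound is the truth for $\ell\ge 2$. Its status is known at the two ends of the range of parameters.

When $k$ is fixed and $\ell\to\infty$, \L{}uczak, Simonovits, and Skokan~\cite{LSS12} proved an upper bound of order $k\ell\cdot 2^k$, and Jenssen and Skokan~\cite{JS21} then established the conjecture. Both proofs use the regularity method, so $\ell$ has to be enormous in terms of $k$. When $\ell$ is fixed and $k\to\infty$, the conjecture was disproved by Day and Johnson~\cite{DJ17}. Steiner~\cite{S26}, adapting a construction of OpenAI for triangles, recently showed that $R_k(C_{2\ell+1})$ is even superexponential in $k$. In the other direction, Axenovich, Cames van Batenburg, Janzer, Michel, and Rundstr\"om~\cite{ACJMR26} proved that
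\[
    R_k(C_{2\ell+1})\le (4\ell-2)^k\cdot k^{k/\ell}+1.
\]
Miyazaki, Mulrenin, Pohoata, and Zheng~\cite{MMPZ26} replaced $k^{k/\ell}$ by $(k!)^{1/\ell}$, and for fixed $\ell$, Huang, Yang, and Chen~\cite{HYC26} saved a further factor $2^{k-o(k)}$.

This leaves the question of how long a cycle has to be for the Bondy--Erd\H{o}s bound to describe its Ramsey number. The upper bounds in \cite{ACJMR26,HYC26,MMPZ26} all exceed $\ell^k$, so they deteriorate as $\ell$ grows with $k$. For example, if $\ell$ is a fixed power of $k$, the results above only place $R_k(C_{2\ell+1})$ between $2^k$ and $k^{O(k)}$. We show that polynomial length already suffices for the lower bound to be asymptotically sharp.

\begin{theorem}\label{thm:sharp}
For all sufficiently large $\ell$ and all $k\le \ell^{1/30}$,
\[
    R_k(C_{2\ell+1})\le \bigl(1+\ell^{-1/30}\bigr)\cdot \ell\cdot 2^k.
\]
\end{theorem}

We have not tried to optimise the constant $30$. For shorter cycles, we remove the factor $\ell^k$ from the known bounds.

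\begin{theorem}\label{thm:uniform}
For all $k,\ell\in\bN$,
\[
    R_k(C_{2\ell+1})\le 8k\ell\cdot 2^k\cdot (2k)^{k/\ell}.
\]
\end{theorem}

Hence $R_k(C_{2\ell+1})\le 8k\ell\cdot 4^k$ for $\ell\ge\log_2(2k)$, and $R_k(C_{2\ell+1})=(2+o(1))^k\,\ell$ whenever $k$ and $\ell/\log k$ tend to infinity. By Steiner's result, no exponential bound is possible unless $\ell$ grows with $k$. For $\ell\ge k\log_2(2k)$, the theorem is within a factor $16k$ of the lower bound. We stress that we do not obtain the exact formula, and that we do not improve the exponent $k/\ell$ of \cite{ACJMR26} for fixed $\ell$.

\cref{thm:uniform} is proved in \cref{sec:uniform} by the weighting argument of \cite{ACJMR26}. The new point is that the edges inside breadth-first layers are set aside and paid for only once, at the end. The proof of \cref{thm:sharp} occupies \cref{sec:expanders,sec:sharp}. We split each colour into bipartite pieces and pieces of average degree at most about $2\ell$, and then apply the Cauchy--Schwarz inequality on the cube $\{0,1\}^k$. Labelling vertices by subcubes goes back to Jenssen and Skokan~\cite{JS21}, and Cauchy--Schwarz takes the place of their nonlinear optimisation. The use of robust expanders with random connecting sets follows Buci\'c and Montgomery~\cite{BM24}, and chains of short cycles were used to adjust path lengths by Liu and Montgomery~\cite{LM23}.

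\textbf{Notation.} A graph $G$ has $\abs{G}$ vertices and $e(G)$ edges, and the length of a path is its number of edges. We write $N(X)$ for the set of vertices with a neighbour in $X$. We write $N^i(v)$ and $N^{\le i}(v)$ for the sets of vertices at distance exactly $i$ and at most $i$ from $v$, adding a subscript $c$ when distances are measured in colour $c$. The number of colours incident to $v$ is $\dcol(v)$. A \emph{$q$-random} set contains each vertex independently with probability $q$.

\section{Setting aside the edges inside layers}\label{sec:uniform}

We first show that the breadth-first layers of a $C_{2\ell+1}$-free graph are sparse. Statements of this kind are well known; see \cite{BS74,EFRS78,V00}.

\begin{lemma}\label{lem:layers}
Let $G$ be a $C_{2\ell+1}$-free graph, let $v\in V(G)$, and let $0\le i\le\ell$. Then the edges of $G[N^i(v)]$ can be directed so that all out-degrees are at most $2\ell-1$.
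\end{lemma}

\begin{proof}
It suffices to show that $G[N^i(v)]$ has no connected subgraph $H$ of minimum degree at least $2\ell$. Suppose that it has one. Fix a breadth-first search tree rooted at $v$, and let $a\in N^{i-j}(v)$ be the last common ancestor of the vertices of $H$, so $1\le j\le \ell$. Label each vertex of $H$ by the child of $a$ from which it descends. At least two labels occur.

Let $m\coloneqq 2(\ell-j)+1$, so $m$ is odd and $1\le m\le 2\ell-1$. The ends of any path of length $m$ in $H$ have the same label, since otherwise the two tree paths to $a$ would complete a cycle of length $2\ell+1$.

Now let $y$ and $y'$ be neighbours of a vertex $x$ in $H$. As $H$ has minimum degree at least $m+1$, we can greedily find a path of length $m-1$ that starts at $x$ and avoids $y$ and $y'$. Both $y$ and $y'$ have the label of its other end. It follows that the ends of every walk of even length in $H$ have the same label. For a path $x_0x_1\dots x_m$ in $H$, the vertices $x_0$, $x_m$, and $x_1$ therefore have the same label. Every vertex of $H$ is joined to $x_0$ or to $x_1$ by a walk of even length, so only one label occurs. This is a contradiction.
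\end{proof}

In the next lemma, a vertex may have up to $2\ell-1$ uncoloured out-edges for each colour that it does not see.

\begin{lemma}\label{lem:weights}
Let $k,\ell\in\bN$ and $\lambda\coloneqq(2k)^{1/\ell}$. Consider a complete graph $G$ in which each edge is either coloured with one of $k$ colours, or is uncoloured and directed. Suppose that there is no monochromatic $C_{2\ell+1}$, and that each vertex $v$ has out-degree at most $(2\ell-1)(k-\dcol(v))$. Then
\[
    \sum_{v\in V(G)}(2\lambda)^{-\dcol(v)}\le 4(2\ell-1)k.
\]
\end{lemma}

\begin{proof}
Let $w(v)\coloneqq(2\lambda)^{-\dcol(v)}$, and extend $w$ additively to sets of vertices. Put $W\coloneqq w(V(G))$ and $D\coloneqq(2\ell-1)k$. Suppose that $G$ is a counterexample, so $W>4D$, and that $\sum_v\dcol(v)$ is as small as possible.

Let $U(v)$ be the set of vertices joined to $v$ by an uncoloured edge. Since weights are at most $1$ and out-degrees are at most $D$, we have $\sum_v w(v)\,w(U(v))\le 2DW$. So some vertex $v$ satisfies $w(U(v))\le 2D<W/2$. As $w(v)\le 1<W/2$, there is a coloured edge at $v$. The sets $N_c^{\le1}(v)$, taken over the colours $c$ incident to $v$, cover $V(G)\setminus U(v)$. Hence one of these colours satisfies $w(N_c^{\le 1}(v))>W/(2k)$. There is now some $i\in[\ell]$ with
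\[
    w\bigl(N_c^{\le i+1}(v)\bigr)\le\lambda\cdot w\bigl(N_c^{\le i}(v)\bigr),
\]
for otherwise $w(N_c^{\le\ell+1}(v))>\lambda^\ell\, W/(2k)=W$.

Split $N_c^{\le i}(v)$ into the union of its even layers and the union of its odd layers, and let $S$ be the heavier part. Delete the vertices of $N_c^{\le i+1}(v)\setminus S$. Each remaining edge of colour $c$ that meets $S$ lies inside a single layer. Uncolour all these edges and direct them according to \cref{lem:layers}.

Every vertex of $S$ loses the colour $c$ and gains at most $2\ell-1$ out-edges, while no vertex gains a colour. So the new graph satisfies the hypotheses, and $\sum_v\dcol(v)$ has decreased. The weights in $S$ grow by a factor of at least $2\lambda$ and no remaining weight decreases. The new total weight is therefore at least
\[
    W-w\bigl(N_c^{\le i+1}(v)\bigr)+2\lambda\cdot w(S)\ge W-w\bigl(N_c^{\le i+1}(v)\bigr)+\lambda\cdot w\bigl(N_c^{\le i}(v)\bigr)\ge W.
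\]
This contradicts the choice of $G$.
\end{proof}

\begin{proof}[Proof of \cref{thm:uniform}]
A $k$-edge-colouring of $K_n$ with no monochromatic $C_{2\ell+1}$ satisfies the hypotheses of \cref{lem:weights}, with no uncoloured edges. Each term of the sum is at least $(2\lambda)^{-k}$, so $n\le(8\ell-4)k\cdot 2^k\cdot(2k)^{k/\ell}$, and the theorem follows.
\end{proof}

\section{Cycles of a given length in expanders}\label{sec:expanders}

Throughout this section, $s$ is a sufficiently large integer, $\ell\ge s^{30}$, and all graphs have at most $e^s$ vertices. We use two standard results.

\begin{itemize}
    \item The Erd\H{o}s--Gallai theorem~\cite{EG59}: a graph $F$ with more than $(L-1)\abs{F}/2$ edges contains a path of length $L$.
    \item McDiarmid's inequality~\cite{M89}: if $Y$ is a function of $m$ independent random variables, and changing any one of them changes $Y$ by at most $b$, then $\Pr(Y\le\bE Y-t)\le\exp(-2t^2/(mb^2))$ for all $t>0$.
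\end{itemize}

Call a graph $H$ an \emph{expander} if it has the following two properties.
\begin{enumerate}
    \item[(E1)] The minimum degree of $H$ is at least $s^{26}$.
    \item[(E2)] For every $X\subseteq V(H)$ with $\abs{X}\le 2\abs{H}/3$, there is a subgraph of $H$ with maximum degree at most $s^8$ and with at least $s^4\abs{X}$ edges, each of which joins $X$ to $V(H)\setminus X$.
\end{enumerate}

Any two vertices of an expander can be linked by a short path through a sparse random set.

\begin{lemma}\label{lem:connect}
Let $H$ be an expander, let $x,y\in V(H)$ be distinct, and let $Z\subseteq V(H)$ have size at most $s^{13}$. Let $R$ be an $s^{-2}$-random subset of $V(H)$. With probability at least $1-e^{-4s}$, there is an $x$--$y$ path of length at most $s^6$ whose interior lies in $R\setminus Z$.
\end{lemma}

\begin{proof}
Add $x$ and $y$ to $Z$, and let $r\coloneqq 8s^5$. Since $(r+1)s^{-8}\le s^{-2}$, we may assume that $R$ contains independent $s^{-8}$-random sets $R_1,\dots,R_{r+1}$. Define
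\[
    X_0\coloneqq N(\{x\})\setminus Z\qquad\text{and}\qquad X_i\coloneqq X_{i-1}\cup\bigl(N(X_{i-1}\cap R_i)\setminus Z\bigr)\quad\text{for } i\in[r].
\]
Each vertex of $X_i$ is joined to $x$ by a walk of length at most $i+1$ with interior in $R\setminus Z$. By (E1), we have $\abs{X_0}\ge s^{26}/2$.

Condition on $R_1,\dots,R_{i-1}$, and suppose that $X\coloneqq X_{i-1}$ has size at most $2\abs{H}/3$. Let $B$ be the subgraph given by (E2), and let $Y$ count the vertices outside $X$ that have a $B$-neighbour in $R_i$. A vertex outside $X$ of degree $d\le s^8$ in $B$ is counted with probability $1-(1-s^{-8})^d\ge d/(2s^8)$, so $\bE Y\ge\abs{X}/(2s^4)$. Adding a vertex of $X$ to $R_i$ changes $Y$ by at most $s^8$. By McDiarmid's inequality,
\[
    \Pr\Bigl(Y\le\frac{\abs{X}}{3s^4}\Bigr)\le\exp\Bigl(-\frac{\abs{X}}{18s^{24}}\Bigr)\le e^{-s^2/36}.
\]
Outside this event, $\abs{X_i}\ge\abs{X}+Y-\abs{Z}\ge(1+s^{-4}/4)\abs{X}$. As $(1+s^{-4}/4)^r\ge e^s$, we conclude that $\abs{X_r}>2\abs{H}/3$ with probability at least $1-re^{-s^2/36}$.

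The same holds for the set $X'_r$ grown in this way from $y$. If both sets are that large, then $\abs{X_r\cap X'_r}>s^{26}/3$, and so $R_{r+1}$ misses $X_r\cap X'_r$ with probability at most $e^{-s^{18}/3}$. A vertex of $X_r\cap X'_r\cap R_{r+1}$ yields an $x$--$y$ walk of length at most $2r+2\le s^6$ with interior in $R\setminus Z$, and this walk contains the required path. The total probability of failure is at most $2re^{-s^2/36}+e^{-s^{18}/3}\le e^{-4s}$.
\end{proof}

Call a graph \emph{sparse} if each of its subgraphs $F$ satisfies $e(F)\le(1+6s^{-2})\,\ell\abs{F}$. The constant here is essentially best possible in the next lemma, as $K_{2\ell}$ shows, and it is the source of the sharp constant in \cref{thm:sharp}.

\begin{lemma}\label{lem:cycle}
Let $H$ be an expander that cannot be made bipartite by deleting at most $s^{13}$ vertices. If $H$ is not sparse, then $H$ contains $C_{2\ell+1}$.
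\end{lemma}

\begin{proof}
We first build a small subgraph containing paths of many consecutive lengths. If $\abs{Z}\le s^{13}$, then $H-Z$ has diameter at most $s^6$ by \cref{lem:connect}. Since $H-Z$ is not bipartite, one of its breadth-first layers spans an edge, and so it contains an odd cycle of length at most $2s^6+1$.

Let $m\coloneqq 2s^6$, and greedily choose $m$ vertex-disjoint odd cycles of length at most $2s^6+1$. On the $j$th cycle, pick two vertices $a_j$ and $b_j$ that split it into arcs whose lengths differ by one. For $j=1,\dots,m-1$ in turn, use \cref{lem:connect} to join $b_j$ to $a_{j+1}$ by a path of length at most $s^6$ whose interior avoids all vertices used so far. These choices are possible because at most $7s^{12}\le s^{13}$ vertices are used in total. Let $Z$ be the set of these vertices. By choosing one arc of each cycle, we see that $H[Z]$ contains $a_1$--$b_m$ paths of all the lengths $p,p+1,\dots,p+m$, for some $p$ with $p+m\le s^{13}$.

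Let $F$ be a subgraph of $H$ with $e(F)>(1+6s^{-2})\,\ell\abs{F}$. Choose disjoint sets $R$ and $R'$ by placing each vertex of $H$, independently, in $R$ with probability $s^{-2}$ and in $R'$ with probability $s^{-2}$. Put $F'\coloneqq F-(Z\cup R\cup R')$. Then
\[
    \bE\,e(F')\ge(1-4s^{-2})\,e(F)-s^{13}\abs{F}\ge(1+s^{-2})\,\ell\abs{F}-s^{13}\abs{F}\ge\ell\abs{F}+1.
\]
Since $e(F')\le e^{2s}$, we have $e(F')>\ell\abs{F}$ with probability at least $e^{-2s}$.

By \cref{lem:connect}, the following holds with probability at least $1-2e^{-3s}$: every vertex outside $Z$ is joined to $a_1$ by a path with interior in $R\setminus Z$, and to $b_m$ by a path with interior in $R'\setminus Z$, both of length at most $s^6$. As $2e^{-3s}<e^{-2s}$, we can fix an outcome in which this holds and also $e(F')>\ell\abs{F}$.

By the Erd\H{o}s--Gallai theorem, $F'$ contains a path of length $2\ell+1$, and hence a path of length $2\ell+1-p-m\ge 1$. Join one end of the latter to $a_1$ through $R\setminus Z$ and its other end to $b_m$ through $R'\setminus Z$. These two connecting paths have some total length $t\le m$. An $a_1$--$b_m$ path of length $p+m-t$ in $H[Z]$ now completes a cycle of length $2\ell+1$.
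\end{proof}

Splitting a graph into expanders gives the structural result that we need.

\begin{lemma}\label{lem:structure}
Let $G$ be a $C_{2\ell+1}$-free graph on $n$ vertices. Then one can delete at most $6n/s^3$ vertices, and at most $2s^{26}n$ further edges, so that every component of the remaining graph is bipartite or sparse.
\end{lemma}

\begin{proof}
While some component $H$ has an edge and is not an expander, do the following. If (E1) fails, delete all edges at a vertex of $H$ of degree less than $s^{26}$. This happens at most once for each vertex.

Otherwise, (E2) fails for some set $X$, which is necessarily non-empty. Let $B$ be a maximal subgraph of maximum degree at most $s^8$ that consists of edges between $X$ and $V(H)\setminus X$. Then $0<e(B)<s^4\abs{X}$, so at most $2\abs{X}/s^4$ vertices have degree $s^8$ in $B$. By maximality, these vertices meet all edges between $X$ and $V(H)\setminus X$ that are not in $B$. Delete these vertices and the edges of $B$.

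After such a step, each vertex of $X$ has either been deleted or lies in a component with at most $2\abs{H}/3$ vertices. Consequently, a vertex belongs to the chosen set $X$ at most $\log_{3/2}n\le 5s/2$ times. The whole process therefore deletes at most $5n/s^3$ vertices and at most $(s^{26}+5s^5/2)\,n\le 2s^{26}n$ further edges.

When the process ends, every component is a single vertex or an expander. From each expander that can be made bipartite by deleting at most $s^{13}$ vertices, delete such a set. Expanders have more than $s^{26}$ vertices, so this removes at most $n/s^{13}$ vertices in total. All other expanders are sparse by \cref{lem:cycle}.
\end{proof}

\section{Consequences for the Bondy--Erd\H{o}s conjecture}\label{sec:sharp}

We now apply \cref{lem:structure} to every colour. A vertex that lies in many sparse components can have many neighbours in them, but it is also assigned a large subcube of $\{0,1\}^k$. The inequality $d\cdot2^{-d}\le 1/2$, valid for all integers $d\ge0$, balances these two effects.

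\begin{proof}[Proof of \cref{thm:sharp}]
Let $s\coloneqq\lfloor\ell^{1/30}\rfloor$, so that $k\le s$ and $\ell\ge s^{30}$. Suppose that $K_n$ has a $k$-edge-colouring without a monochromatic $C_{2\ell+1}$. We show that $n\le(1+14s^{-2})\,\ell\cdot2^k$, which implies the theorem when $\ell$ is large. By passing to a subgraph, we may assume that $n\le2\ell\cdot2^k\le e^s$.

Apply \cref{lem:structure} to the graph of each colour $c\in[k]$, and let $G_c$ be the graph that remains. Let $V$ be the set of vertices that belong to every $G_c$, and let $n'\coloneqq\abs{V}$. Then $n'\ge(1-6s^{-2})\,n$. Let $E_0$ be the set of edges within $V$ that belong to no $G_c$. Then $\abs{E_0}\le2ks^{26}n\le4s^{27}n'$.

Fix a proper colouring of each bipartite component of each $G_c$ with $0$ and $1$. For $x\in V$, let $Q_x$ be the set of all $p\in\{0,1\}^k$ such that, whenever $x$ lies in a bipartite component of $G_c$, the coordinate $p_c$ equals the value of $x$ in that component. Let $d(x)$ be the number of colours $c$ for which $x$ lies in a non-bipartite component of $G_c$. Put $a_x\coloneqq2^{-d(x)}=1/\abs{Q_x}$.

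The function $f\coloneqq\sum_{x\in V}a_x\mathbf{1}_{Q_x}$ on $\{0,1\}^k$ has sum $n'$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
    \frac{(n')^2}{2^k}\le\sum_{p\in\{0,1\}^k}f(p)^2=\sum_{x,y\in V}a_xa_y\abs{Q_x\cap Q_y}.
\end{equation}
The term of $(x,y)$ on the right is at most $\min(a_x,a_y)\le1$, and it vanishes if $xy$ is an edge of a bipartite component of some $G_c$. The terms with $x=y$ or $xy\in E_0$ contribute at most $n'+8s^{27}n'\le s^{-2}\ell n'$.

Every other term comes from an edge of some $F_c$, where $F_c$ is the union of the non-bipartite components of $G_c$, restricted to $V$. The graph $F_c$ is sparse, so
\[
    \sum_{xy\in E(F_c)}\min(a_x,a_y)=\int_0^1e\bigl(F_c[\{x\in V(F_c):a_x\ge u\}]\bigr)\,du\le(1+6s^{-2})\,\ell\sum_{x\in V(F_c)}a_x.
\]
Each vertex $x$ belongs to exactly $d(x)$ of the graphs $F_c$, and each edge gives two ordered pairs. These terms therefore contribute at most
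\[
    2(1+6s^{-2})\,\ell\sum_{x\in V}d(x)\,2^{-d(x)}\le(1+6s^{-2})\,\ell n'.
\]
Substituting into \eqref{eq:cs} gives $n'\le(1+7s^{-2})\,\ell\cdot2^k$, and hence $n\le(1+14s^{-2})\,\ell\cdot2^k$.
\end{proof}

\end{document}
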